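\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\W{\mathcal{W}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\B{\mathcal{B}}
\def\P{\mathcal{P}}
\def\ve{\varepsilon}
\def\lan{\langle}
\def\ran{\rangle}
\def\div{\operatorname{div}}

\title[Willmore minimizers and Fekete points]
{Willmore minimizers with small isoperimetric ratio:\\
sharp asymptotics, Fekete points and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study surfaces of any genus $g$ in $\R^3$ which minimize the Willmore
energy for a small prescribed isoperimetric ratio $\sigma$. They are known to
approach a double sphere with $g+1$ catenoidal necks. We show that the
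minimal energy is $8\pi-(\frac{4\pi}{9}(g+1)+o(1))\,\sigma^2/|\log\sigma|$,
find the next term, and determine the size of the necks and the Lagrange
multiplier. The necks converge to a minimizer of the logarithmic energy of
$g+1$ points on the sphere. For $g\le 5$ and $g=11$ we prove that the
minimizer is unique when $\sigma$ is small, and identify its symmetries. In
particular, the minimizing spheres and tori are then surfaces of revolution.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\partial\Omega$ be a closed, connected, smoothly embedded surface
in $\R^3$, with area measure $\mu$, exterior normal $\nu$ and mean curvature
$H=\div_\Sigma\nu$. Its isoperimetric ratio and Willmore energy are
$$
\sigma(\Sigma)=6\sqrt\pi\,\frac{|\Omega|}{\mu(\Sigma)^{3/2}},
\qquad \W(\Sigma)=\frac14\int_\Sigma H^2\,d\mu .
$$
Denote by $\beta_g(\sigma)$ the infimum of $\W$ for genus $g$ and ratio
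$\sigma\in(0,1)$. It is attained by a smooth embedded surface, and
$\beta_g(\sigma)<8\pi$. This is due to Schygulla \cite{Schy12} for $g=0$. The
general case was completed by Kusner and McGrath \cite{KM23}, following
\cite{KMR14,MS,Scha}. A minimizer satisfies $D\W=\Lambda\,D\sigma$ with a
Lagrange multiplier $\Lambda\in\R$.

For $\sigma\to0$, Schygulla showed that minimizing spheres converge to a
double sphere. Kuwert and Li \cite{KL18} proved that the two sheets are joined
by a catenoid. They compared the logarithms of the blowup scales, and showed
that the quotient of $\Lambda$ and the neck size has a limit. Metsch
\cite{Met} studied the neck for minimizers in the axially symmetric class.
Recently Scharrer, Schlierf and West \cite{SSW} obtained two spheres and $g+1$
catenoids for every $g\ge1$; their bubble trees allow necks of different sizes
which may cluster. Scharrer \cite{Scha} asked how the necks are distributed on
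the sphere, and whether they are antipodal for tori. Kusner and McGrath
\cite{KM23} asked whether minimizers with small ratio have symmetries.

To state our results put $n=g+1$, and define $\ve$ and $\tau\in(0,1/e)$ by
\begin{equation}\label{eqtau}
\ve=\frac{\sqrt2}{3}\,\sigma=\tau\log\frac1\tau,
\qquad\mbox{so that}\quad \tau\sim\frac{\sqrt2}{3}\,\frac{\sigma}{|\log\sigma|}.
\end{equation}
We call $\Sigma$ \emph{normalized} if $\mu(\Sigma)=8\pi$ and
$\int_\Sigma x\,d\mu=0$; then $|\Omega|=8\pi\ve$. The logarithmic energy of
$p=(p_1,\dots,p_n)\in(\S^2)^n$ is
$$
\E(p)=\sum_{i\ne j}\log\frac1{|p_i-p_j|}.
$$
Its minimizers are the \emph{Fekete configurations}, and we write $\E_n$ for
the minimum ($\E_1=0$). Let $c_0=\log2-\frac12$ be the mean value of
$\log|y-p_i|$ over $y\in\S^2$. The function
$$
\Gamma_p(y)=\sum_{i=1}^n\Big(\log|y-p_i|-c_0+\frac34\lan y,p_i\ran\Big)
$$
is orthogonal in $L^2(\S^2)$ to all affine functions.

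\begin{thm}\label{main}
For every $g\ge0$ we have, as $\sigma\to0$,
\begin{equation}\label{eqexpansion}
\beta_g(\sigma)=8\pi-2\pi n\,\ve\tau+2\pi(\E_n+\kappa_n)\,\tau^2+o(\tau^2),
\end{equation}
where $\kappa_n=n(n+1)\log2-\frac n2-\frac{n^2}4$. Let $\Sigma_k$ be
normalized minimizers of genus $g$ with $\sigma_k\to0$. After passing to a
subsequence, there is a Fekete configuration $p$ such that:
\begin{itemize}
\item[(1)] $\Sigma_k$ is the union of the two radial graphs
$\{e^{\pm u_{k,\pm}(y)}y:y\in U_k\}$, where $U_k$ is the complement in $\S^2$
of $n$ discs which shrink to $p_1,\dots,p_n$.
\item[(2)] There are $q_{k,i}\to p_i$ such that $(\Sigma_k-q_{k,i})/\tau_k$
converges locally smoothly to the catenoid with center $0$, axis $\R p_i$ and
waist radius $1$.
\item[(3)] $(u_{k,\pm}-\ve_k)/\tau_k\to\Gamma_p$ locally smoothly on
$\S^2\setminus\{p_1,\dots,p_n\}$.
\item[(4)] $\Lambda_k/\tau_k\to-\frac{4\sqrt2}{3}\pi n$.
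\end{itemize}
\end{thm}

We call a Fekete configuration \emph{nondegenerate} if the kernel of the
Hessian of $\E$ consists of the infinitesimal rotations $(\omega\times p_i)_i$.

\begin{thm}\label{unique}
Assume that the Fekete configuration of $g+1$ points is nondegenerate, and
unique up to $O(3)$ and relabeling. This is the case for $g=0,1,2,3,4,5,11$.
Then there is $\sigma_g>0$ such that for $0<\sigma<\sigma_g$:
\begin{itemize}
\item[(1)] The minimizer of genus $g$ and ratio $\sigma$ is unique up to
similarities.
\item[(2)] For $g=0,1$ it is a surface of revolution.
\item[(3)] For $g\ge2$ its symmetry group is conjugate to that of the Fekete
configuration.
\end{itemize}
\end{thm}

For $g=1,2,3,4,5,11$ the configurations are an antipodal pair, an equatorial
equilateral triangle, the regular tetrahedron, the triangular bipyramid, the
octahedron and the icosahedron.

The proof of Theorem \ref{main} uses the conformal model $\S^2\times\R$ of
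$\R^3\setminus\{0\}$, in which $\W-8\pi$ splits into nonnegative terms and an
electrostatic energy of the necks. The latter is analogous to the renormalized
energy of Ginzburg--Landau vortices \cite{BBH94}, and Fekete points arise in a
similar way for the sphere with small traps \cite{CSW09}. Our comparison
surfaces follow the gluing scheme of Kusner and McGrath \cite{KM23}, based on
\cite{Kap17}, which gave an energy gain of order $\lambda^2|\log\lambda|$ for
necks of radius $\lambda$. For Theorem \ref{unique} we apply conservation laws
(compare \cite{Riv08}) to the normalized difference of two minimizers. This
strategy is familiar from semilinear equations, see e.g.\ \cite{BJLY19}.

In the theory of vesicles the problem is Canham's model at small reduced
volume, and the axially symmetric solutions of genus zero are called
stomatocytes \cite{Sei97}. Based on numerical evidence, Yu and Chen \cite{YC}
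conjectured that minimizers of genus $0$ and $1$ are unique, and that they are
surfaces of revolution (for tori, up to the ratio of the rotational Clifford
torus). Theorem \ref{unique} proves this for small $\sigma$. We do not treat
the remaining values of $\sigma$, and our argument gives no explicit $\sigma_g$.

\section{Bubble Limits in Arbitrary Genus}\label{secbubble}

Let $\Sigma=\Sigma_k$ be normalized minimizers with $\sigma_k\to0$. We mostly
omit the index $k$ and pass to subsequences freely; constants do not depend on
$k$. The qualitative picture in this section is that of
\cite{Schy12,KL18,SSW}. We derive it in the extrinsic form needed later, by
the point selection used for minimal surfaces in \cite{Ros95}.

Put $b=-3\Lambda/(4\sqrt2\pi)$. For any vector field $V$ we have
\begin{equation}\label{eqweak}
D\W(V)+\frac b2\,\B(V)=0,\qquad
\B(V)=\int_\Sigma\Big(1-\frac32\ve H\Big)\lan V,\nu\ran\,d\mu .
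\end{equation}
Note that $\B(V)=\int_\Omega\div V-\frac32\ve\int_\Sigma\div_\Sigma V$.
Equivalently,
\begin{equation}\label{eqEL}
\Delta H+|A^\circ|^2H=b\Big(1-\frac32\ve H\Big).
\end{equation}
By Gau{\ss}--Bonnet, $\int|A|^2d\mu<16\pi+8\pi n$. Simon's monotonicity
formula \cite{Sim93} gives a diameter bound, the estimate
$\mu(B_r(x))\le Cr^2$, and for $r<R$, $\eta>0$
\begin{equation}\label{eqmono}
r^{-2}\mu(B_r(x))\le(1+\eta)R^{-2}\mu(B_R(x))+C_\eta\int_{B_R(x)}H^2\,d\mu .
\end{equation}

\begin{lem}
The sequence $b$ is bounded.
\end{lem}

\begin{proof}
As $\Sigma$ is connected with diameter bounded below, for any $\eta>0$ there
are a fixed $r>0$ and points $x\in\Sigma$ with $\int_{B_r(x)}|A|^2<\eta$. Take
$\eta$ small. By Simon's graphical decomposition \cite[Lemma 2.1]{Sim93}, for
some $r'\in(r/4,r/2)$ the component $D$ of $\Sigma\cap B_{r'}(x)$ through $x$
is a connected graph of small slope, up to a set of area small compared to
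$r^2$. Let $a$ be the unit normal of the base plane, and let $\zeta$ be a
cutoff between $B_{r/8}(x)$ and $B_{r/4}(x)$. Take $V=\zeta a$ on $D$ and $V=0$ on
$\Sigma\setminus D$. Then $|\B(V)|\ge cr^2-C\ve$, whereas
$|D\W(V)|\le C(r)\int(|A|^2+|A|)\le C$.
\end{proof}

We can now use the small energy estimate for \eqref{eqEL} from
\cite[Lemma 6.1]{KL18}, which rests on \cite{KS01}: if $r\le1$ and
$\int_{B_r(x)}|A|^2<\eta_0$, then $|\nabla^jA|\le C_jr^{-1-j}$ on
$B_{r/2}(x)$. Thus $\Sigma$, and every blowup $(\Sigma-x_k)/r_k$ with
$x_k\in\Sigma$, $r_k\to0$, subconverges smoothly with finite multiplicity away
from finitely many points, at which the curvature concentrates.

\begin{lem}\label{lemblowup}
The limit of $\Sigma$ is $\S^2$ with multiplicity two, and $H^2d\mu$ does not
concentrate. A blowup limit without concentration points is either flat, or a
catenoid of multiplicity one. A blowup limit with a concentration point is a
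plane of multiplicity two through that point.
\end{lem}

\begin{proof}
The varifold limit $\mu_\infty$ of $\Sigma$ has mass $8\pi$ and
$\int|\vec H|^2d\mu_\infty\le32\pi$. Let $z$ be a point of its support which is
not a concentration point. At least two sheets pass through $z$, because
$|\Omega|\to0$. In the identity \cite[Appendix A]{KS04}
$$
\pi\,\Theta(\mu_\infty,z)+\int\Big|\frac14\vec H+\frac{(x-z)^\perp}{|x-z|^2}\Big|^2d\mu_\infty(x)
=\frac1{16}\int|\vec H|^2\,d\mu_\infty
$$
the integral on the left therefore vanishes, and
$\int|\vec H|^2d\mu_\infty=32\pi$. Use this for a countable dense set of $z$
and one generic $x$ with $\vec H(x)\ne0$. It follows that the support lies in a
round sphere. The multiplicity is constant and equal to two, and the sphere is
$\S^2$ by normalization. No Willmore energy is lost, so $H^2d\mu$ does not
concentrate. By connectedness, $\Sigma\to\S^2$ also in Hausdorff distance.

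Blowup limits are thus stationary, with area ratios at most $2\pi$ by
\eqref{eqmono}. Their sheets do not cross, so they are disjoint or equal by the
maximum principle. A nonflat limit without concentration is therefore a
connected, complete, embedded minimal surface of multiplicity one, with finite
total curvature and two ends. It is a catenoid by \cite{Scho83}. Near a
concentration point $z$, point selection gives a nonflat blowup of bounded
curvature at a smaller scale, that is, a catenoid. By \eqref{eqmono} all area
ratios of the limit at $z$ equal $2\pi$. So the limit is a cone, whose support
is smooth away from the vertex. It is a double plane.
\end{proof}

A \emph{neck} is a sequence $(q,\lambda)$, $\lambda\to0$, such that
$(\Sigma-q)/\lambda$ converges smoothly to a catenoid with center $0$ and waist
radius $1$. Two necks are \emph{distinct} if
$|q-q'|/(\lambda+\lambda')\to\infty$. The spheres contribute $16\pi$ to
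$\int|A|^2$ and each neck contributes $8\pi$, so there are at most $n$ pairwise
distinct necks. Fix a subsequence and a family $(q_i,\lambda_i)$,
$1\le i\le m$, of such necks with $m\le n$ maximal. Put
$$
\rho_i(x)=\lambda_i+|x-q_i|,\qquad\rho=\min\{1,\rho_1,\dots,\rho_m\}.
$$

\begin{lem}\label{lemrho}
We have $\rho^{1+j}|\nabla^jA|\le C_j$ on $\Sigma$ for all $j\ge0$.
\end{lem}

\begin{proof}
It suffices to treat $j=0$. Suppose that the maximum of $\rho|A|$ tends to
infinity, and is attained at $x_k$. Then $|x_k-q_i|/\lambda_i\to\infty$ for all
$i$. At the scale $|A(x_k)|^{-1}=o(\rho(x_k))$ the curvature is locally bounded
and the limit is nonflat. This yields a further distinct neck, contradicting
the choice of $m$.
\end{proof}

Consequently any sequence $x_k\in\Sigma$ has a subsequence of one of three
types.
\begin{itemize}
\item[(S)] $\rho(x_k)\ge c>0$. Near $x_k$ we have smooth convergence to the
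double sphere.
\item[(C)] $|x_k-q_i|\le C\lambda_i$ for some $i$. Then $\rho(x_k)$ is
comparable to $\lambda_i$, and at this scale we see the catenoid.
\item[(P)] $\rho(x_k)\to0$ and $\lambda_i/\rho_i(x_k)\to0$ for all $i$. Then
$(\Sigma-x_k)/\rho(x_k)$ converges to a double plane, smoothly away from the
nonempty finite set of limits of the $(q_i-x_k)/\rho(x_k)$.
\end{itemize}
In (S) and (P) the two sheets are ordered by embeddedness. Hence each is a
single-valued graph, and their normals $\nu$ are asymptotically opposite.

\section{Orientation of the Necks}\label{secorient}

Write $x=e^ty$ with $y\in\S^2$, and let $\theta=\lan\nu,y\ran$. The metric
$|x|^{-2}dx^2$ is the product metric of $\S^2\times\R$. In this metric $\Sigma$
has area measure $d\hat\mu=e^{-2t}d\mu$ and mean curvature $h=e^tH-2\theta$.
As $\partial_t$ is a Killing field, $\int h\theta\,d\hat\mu=0$. Thus for any
closed surface in $\R^3\setminus\{0\}$
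\begin{equation}\label{eqcyl}
\W=\int_\Sigma\Big(\frac14h^2+\theta^2\Big)\,d\hat\mu .
\end{equation}
Define $\delta>0$ by
$$
\delta^2=\ve^2+\int_\Sigma(h^2+1-\theta^2)\,d\hat\mu .
$$
Then $\delta\to0$ by Lemma \ref{lemblowup}. On a disc of radius $c\rho(x)$,
rescaled to unit size, the function $\rho(x)h$ has bounded derivatives of all
orders and $L^2$ norm at most $C\delta$. By interpolation its $C^1$ norm is at
most $C\delta^{1/2}$. Hence
\begin{equation}\label{eqH}
\rho|H|+\rho^2|\nabla H|\le C(\delta^{1/2}+\rho).
\end{equation}

\begin{lem}\label{lemdecay}
We have $\rho|A|\le C\varpi$, where
$\varpi=\delta^{1/2}+\rho^{1/2}+\sum_i(\lambda_i\rho)^{1/2}/\rho_i$.
\end{lem}

\begin{proof}
Suppose that the maximum of $\rho|A|/\varpi$ tends to infinity, and is attained
at $x_k$. Then $\varpi(x_k)\to0$ by Lemma \ref{lemrho}, so we are in case (P),
and $a_k=(\rho|A|)(x_k)\to0$. Rescale by $\rho(x_k)$ and write the sheet through
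$x_k$ as the graph of $v_k$ over its tangent plane, so that $v_k(0)=0$ and
$Dv_k(0)=0$. The domains exhaust $\C\setminus\mathcal S$, where
$\mathcal S\neq\emptyset$ is finite.

The quotient $\rho/\rho(x_k)$ tends to $d=\operatorname{dist}(\cdot,\mathcal S)$.
Each $\rho_i(x_k)/\rho_i$ tends to $1$, or to $|z_i|/|z-z_i|$ with
$z_i\in\mathcal S$. By the choice of $x_k$,
$$
\limsup_{k\to\infty}|D^2v_k|/a_k\le C(d^{-1/2}+d^{-3/2})
$$
locally uniformly. By \eqref{eqH} the mean curvature of the graph is $o(a_k)$
in $C^1_{loc}$. Schauder estimates show that $v_k/a_k$ subconverges in
$C^2_{loc}$ to a harmonic function $v$ with $|D^2v(0)|=1$. The holomorphic
function $\partial_z^2v$ has at most simple poles. Its residues vanish, since it
is the derivative of the single-valued function $\partial_zv$. So it is entire,
and it decays at infinity. This gives $D^2v=0$, a contradiction.
\end{proof}

\begin{lem}\label{lemtilt}
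If $x_k\in\Sigma$ and $\rho(x_k)\ge\delta^5$, then
$$
1-|\theta(x_k)|\le C\sum_i\big(\lambda_i/\rho_i(x_k)\big)^{1/2}+o(1).
$$
\end{lem}

\begin{proof}
We may assume $\rho(x_k)\to0$. There are $C,r_0>0$ such that, for large $k$, any
$x\in\Sigma$ with $\rho(x)\le r_0$ is joined to a point where $\rho=2\rho(x)$ by
a path in $\Sigma$ of length at most $C\rho(x)$, on which $\rho\ge\rho(x)/C$.
Indeed, a sequence of counterexamples would be of type (C) or (P), and in both
limits such a path exists.

Fix $r\le r_0$. By concatenation we join $x_k$ to a point where $\rho\ge r$, by a
path of length at most $Cr$ on which $\rho\ge c(\rho(x_k)+l)$. Here $l$ is the
arclength. As $\rho_i\ge\max\{\rho,\rho_i(x_k)-l\}$, we also have
$\rho_i\ge c(\rho_i(x_k)+l)$. By Lemma \ref{lemdecay}, the change of $\nu$ along
the path is at most
$$
C\delta^{1/2}|\log\delta|+Cr^{1/2}+C\sum_i\big(\lambda_i/\rho_i(x_k)\big)^{1/2}.
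$$
The change of $y$ is at most $Cr$, and $|\theta|\to1$ at the endpoint. Now let
$k\to\infty$ and then $r\to0$.
\end{proof}

We do not yet know that all necks are large enough for this lemma, so we cut
out the very small ones. Choose $s=\delta^\gamma$, $\gamma\in(3,4)$, such that
each of the finitely many quotients $\lambda_i/s$ and $|q_i-q_j|/s$ tends to $0$
or to $\infty$. Let $I=\{i:\lambda_i/s\to\infty\}$ and $y_i=q_i/|q_i|$.

For $i\in I$, Lemma \ref{lemtilt} shows that the axis of the catenoid has the
direction $\lim y_i$. Hence $\theta$ vanishes transversally on a curve
$\gamma_i$, which after rescaling converges smoothly to the waist circle. The
projection $x\mapsto y$ has a fold along $\gamma_i$. It maps $\gamma_i$ to the
boundary of an almost round disc $D_i$ of radius $\lambda_i$, and nearby points
of $\Sigma$ to the outside of $D_i$.

The indices $j\notin I$ form clusters, defined by $|q_j-q_{j'}|=o(s)$. For one $j$
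in each cluster, put $D_j'=\{y\in\S^2:|y-y_j|<s\}$ and remove from $\Sigma$ the
part in $\{y\in D'_j,\ |t-t(q_j)|<s\}$. At the scale $s$ around $q_j$ we see a
double plane orthogonal to $\lim y_j$, with one concentration point. So two
boundary curves arise over $\partial D_j'$, on which $\theta\to1$ and
$\theta\to-1$ respectively. Let $U$ be the complement in $\S^2$ of all $D_i$ and
$D_j'$.

\begin{lem}\label{lemgraph}
The discs are disjoint, and $|y_i-y_j|/(\lambda_i+\lambda_j)\to\infty$ for
$i\ne j$ in $I$. Over $U$ the surface consists of two graphs $t=\pm u_\pm(y)$,
and $\Omega=\{-u_-<t<u_+\}$ there. We have $u_++u_-=0$ on $\partial D_i$. The rest
of $\Sigma$ has area $O(s^2)$.
\end{lem}

\begin{proof}
On the part of $\Sigma$ that was not removed we have $\rho\ge s/2$. By Lemma
\ref{lemtilt}, $\theta$ vanishes there only on the curves $\gamma_i$. On each of
its subsets $\{\pm\theta>0\}$ the projection is a local diffeomorphism, and the
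number of preimages drops by one when a disc is entered. So this number, plus
the sum of the characteristic functions of the discs, is constant. By (S) the
constant is one. Finally, for each fixed $R$ the $i$-th catenoid already covers
$\{|y-y_i|<R\lambda_i\}\setminus D_i$, so that no other disc meets this set.
\end{proof}

For either graph we use the notation
$$
J=\sqrt{1+|\nabla u|^2},\qquad Z=\nabla u/J,\qquad\mbox{so that}\quad
d\hat\mu=J\,dy,\quad|\theta|=1/J,\quad h=-\div Z .
$$
The field $Z$ is continuous up to $\partial D_i$, where it is the exterior unit
normal of $D_i$.

\section{Construction of Comparison Surfaces}

For radii $\lambda_i\ge0$ and points $y_i\in\S^2$, $1\le i\le n$, put
$T=\sum\lambda_i$ and
$$
\F=-2\ve T+\sum_i\lambda_i^2\Big(\log\frac1{\lambda_i}+c_0\Big)
+\sum_{i\ne j}\lambda_i\lambda_j\log\frac1{|y_i-y_j|}+\Big(c_0+\frac14\Big)T^2,
$$
omitting terms with a zero radius. With $\ell=\log(1/\tau)$ and
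$\lambda_i=\xi_i\tau$, this reads
\begin{equation}\label{eqF}
\begin{split}
\frac{\F+n\ve\tau}{\tau^2}={}&\ell\sum_i(\xi_i-1)^2+\sum_i\xi_i^2(c_0-\log\xi_i)\\
&+\sum_{i\ne j}\xi_i\xi_j\log\frac1{|y_i-y_j|}
+\Big(c_0+\frac14\Big)\Big(\sum_i\xi_i\Big)^2 .
\end{split}
\end{equation}
If all $\xi_i=1$, the right hand side is $\E(y_1,\dots,y_n)+\kappa_n$.

\begin{lem}\label{lemupper}
The inequality $\le$ holds in \eqref{eqexpansion}.
\end{lem}

\begin{proof}
Fix a Fekete configuration $p$, and put $r_i=|y-p_i|$, $r=\min r_i$. By the
implicit function theorem, with parameter $1/\ell$, the system
\begin{equation}\label{eqmatch}
\lambda_i\log\frac2{\lambda_i}=\ve+\sum_{j\ne i}\lambda_j\log|p_i-p_j|-c_0T
\end{equation}
has a solution with $\xi_i=1+O(1/\ell)$, which is continuous in $\ve$. Let
$v=\ve+\sum\lambda_j(\log r_j-c_0)$. Then $\Delta v=-T/2$ away from the $p_i$. By
\eqref{eqmatch}, the function $v-\lambda_i\log(2r_i/\lambda_i)$ vanishes at $p_i$,
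and it is $O(\tau)$ in $C^2$ near $p_i$. Let $\chi(r)$ be a fixed smooth cutoff
function of $\log r/\log\tau$, equal to $1$ for $r\le\tau^{3/5}$ and to $0$ for
$r\ge\tau^{1/2}$. On $U=\{r_i\ge\lambda_i\mbox{ for all }i\}$ define
$$
u=v+\sum_i\chi(r_i)\Big(\lambda_i\operatorname{arcosh}\frac{r_i}{\lambda_i}-v\Big).
$$
The graphs $t=\pm u$ form a smooth embedded surface of genus $g$.

For $r\le\tau^{3/5}$ it is a catenoid in coordinates in which the metric is
Euclidean up to $O(r^2)$, with first derivatives $O(r)$. There $|h|\le Cr$.
Elsewhere $|\nabla^ju|\le C\tau r^{-j}$ for $j=1,2$, and
$h=T/2+O(\tau^3r^{-4})$, with an additional error $O(\tau/(r\ell))$ on
$\{\tau^{3/5}\le r\le\tau^{1/2}\}$. Therefore
$$
\int(h-T/2)^2\,d\hat\mu=o(\tau^2).
$$
Moreover $\int_Uh=|\partial U|=2\pi T+O(\tau^3)$, $\|u-\ve\|_{L^2}=O(\tau)$ and
$\int_U(u-\ve)=O(\ve^2)$. It follows that
$$
\int_U\lan Z,\nabla u\ran=\int_Uuh=2\pi\ve T+o(\tau^2).
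$$
Now $2/J=2-\lan Z,\nabla u\ran+(J-1)^2/J$. On a half catenoid of waist radius
one, the last term has integral $\pi$. As $|U|=4\pi-\pi\sum\lambda_i^2$, we get
from \eqref{eqcyl} and dominated convergence
$$
\W=8\pi-2\pi\ve T-\pi\sum_i\lambda_i^2+\frac\pi2T^2+o(\tau^2).
$$
Multiplying \eqref{eqmatch} by $\lambda_i$ and summing, we see that this equals
$8\pi+2\pi\F+o(\tau^2)$. By \eqref{eqF}, this is the right hand side of
\eqref{eqexpansion}.

The Euclidean area and volume are $8\pi+O(\ve^2)$ and $8\pi\ve+O(\ve^2)$. By
continuity, a change of the parameter $\ve$ by $O(\ve^2)$ achieves the ratio
$\sigma$ exactly. This alters the expansion only by $o(\tau^2)$.
\end{proof}

\section{Asymptotics of the Energy and the Necks}\label{secasy}

We return to the minimizers and to the notation of Section \ref{secorient}.
Changing $\lambda_i$ by a factor $1+o(1)$, we arrange
$|\partial D_i|=2\pi\lambda_i$ for $i\in I$. Put $T=\sum_{i\in I}\lambda_i$. On a
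catenoid the integral of $1-\theta^2$ is infinite, so
\begin{equation}\label{eqT}
T=o(\delta).
\end{equation}
Extend $u_\pm$ into the discs with bounded Lipschitz constant, and extend $Z_\pm$
and $h_\pm$ by zero. In the sense of distributions,
\begin{equation}\label{eqdiv}
\div Z_\pm=\alpha_\pm-h_\pm\quad\mbox{on }\S^2 .
\end{equation}
Here the measure $\alpha_\pm$ is arclength on the $\partial D_i$, plus a measure of
density at most one in modulus on the $\partial D_j'$. In particular
$\int h_\pm=2\pi T+O(s)$. Since $\int_U(J-1)\le\int_U(J-1/J)\le\delta^2$, we have
\begin{equation}\label{eqgrad}
\|Z_\pm\|_{L^2}\le C\delta,\qquad\|\nabla u_\pm-Z_\pm\|_{L^1}\le C\delta^2 .
\end{equation}
Bars will denote mean values over $\S^2$. By the Sobolev inequality
$\|u_\pm-\bar u_\pm\|_{L^2}\le C\delta$, and we know that $u_\pm\to0$ uniformly.
Expanding the conditions $|\Omega|=8\pi\ve$, $\mu(\Sigma)=8\pi$ and
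$\int x\,d\mu=0$, we find that $\bar u_++\bar u_--2\ve$, $\bar u_+-\bar u_-$ and
$\int(u_+-u_-)y$ are all $O(\delta^2+\bar u_+^2+\bar u_-^2)$. Hence
\begin{equation}\label{eqmean}
\bar u_\pm=\ve+O(\delta^2),\qquad\int_{\S^2}(u_+-u_-)\,y=O(\delta^2).
\end{equation}

Let $\phi_\pm$ be the solution of $-\Delta\phi_\pm=h_\pm-\bar h_\pm$ with mean zero,
and let $h^{(j)}_\pm$ be the component of $h_\pm$ in the spherical harmonics of
degree $j$. Put $Y_\pm=Z_\pm-\nabla\phi_\pm$ and
\begin{gather*}
P=\frac14\Big(\int_\Sigma h^2d\hat\mu-\sum_\pm\int_Uh_\pm^2\Big),\qquad
Q_\pm=\sum_{j\ge2}\Big(\frac14-\frac1{2j(j+1)}\Big)\|h_\pm^{(j)}\|_{L^2}^2,\\
\mathcal R_\pm=J_\pm-1-\tfrac12|Z_\pm|^2 .
\end{gather*}
These quantities are nonnegative, the last one because $J=(1-|Z|^2)^{-1/2}$.

\begin{lem}\label{lemsplit}
We have
\begin{equation*}
\begin{split}
\W-8\pi={}&P+\sum_\pm\Big(Q_\pm+\frac12\int_{\S^2}|Y_\pm|^2+\int_U\mathcal R_\pm\Big)\\
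&+\frac\pi2T^2-2\,|\S^2\setminus U|-4\pi\ve T+O(\delta^{5/2}).
\end{split}
\end{equation*}
\end{lem}

\begin{proof}
Insert $1/J=J-\lan Z,\nabla u\ran$ in \eqref{eqcyl} and integrate by parts. The
boundary terms of the two sheets cancel on $\partial D_i$, and they are $O(s)$ on
$\partial D_j'$. Thus
$$
\W=P+\sum_\pm\int_U\Big(\frac14h_\pm^2+1+\frac12|Z_\pm|^2+\mathcal R_\pm-u_\pm h_\pm\Big)+O(s).
$$
We have $\|h_\pm\|_{L^2}\le\delta$, and $|h_\pm|\le C/s\le C\delta^{-4}$ by Lemma
\ref{lemrho}. So
$\|\nabla\phi_\pm\|_{L^\infty}\le C\|h_\pm\|_{L^{20/9}}\le C\delta^{1/2}$. By
\eqref{eqgrad} and \eqref{eqmean}, on each sheet
$$
\int uh=\bar u\int h+\int\lan\nabla u,\nabla\phi\ran
=2\pi\ve T+\int\lan Z,\nabla\phi\ran+O(\delta^{5/2}).
$$
It remains to note that
$\frac12|Z|^2-\lan Z,\nabla\phi\ran=\frac12|Y|^2-\frac12|\nabla\phi|^2$ and
\[
\frac14\int h^2-\frac12\int|\nabla\phi|^2=\frac1{16\pi}\Big(\int h\Big)^2+Q .\qedhere
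\]
\end{proof}

\begin{lem}\label{lemdelta}
We have $\delta\le C\ve$.
\end{lem}

\begin{proof}
Suppose $\ve/\delta\to0$. By $\W<8\pi$, \eqref{eqT} and Lemma \ref{lemsplit}, the
terms $P$, $Q_\pm$, $\int|Y_\pm|^2$ and $\int\mathcal R_\pm$ are $o(\delta^2)$. So
there are $a_\pm\in\R^3$ with $h_\pm/\delta\to2\lan a_\pm,y\ran$ and
$Z_\pm/\delta\to\nabla\lan a_\pm,y\ran$ in $L^2$. By \eqref{eqgrad} and
\eqref{eqmean}, $u_\pm/\delta\to\lan a_\pm,y\ran$ in $W^{1,1}$, and $a_+=a_-$. As
$u_++u_-\ge0$ on $U$, we must have $a_\pm=0$. But then $\int h^2d\hat\mu$ and
$\int_U(J_\pm-1)$ are $o(\delta^2)$. Since $J-1/J\le2(J-1)$, this contradicts the
definition of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The energy.} Let
$$
\psi_\pm(y)=\frac1{2\pi}\int\big(\log|y-y'|-c_0\big)\,d\alpha_\pm(y').
$$
By \eqref{eqdiv} we have $\div Y_\pm=\Delta\psi_\pm$, hence
\begin{equation}\label{eqhodge}
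\int|Y_\pm|^2=\int|Y_\pm-\nabla\psi_\pm|^2-\int\psi_\pm\,d\alpha_\pm .
\end{equation}
The curves $\partial D_i$ are almost round and well separated, and the circles
$\partial D'_j$ contribute $O(s)$. So
$$
-\frac1{2\pi}\int\psi_\pm\,d\alpha_\pm=c_0T^2+\sum_{i}\lambda_i^2\log\frac1{\lambda_i}
+\sum_{i\ne j}\lambda_i\lambda_j\log\frac1{|y_i-y_j|}+o(T^2)+O(s),
$$
with sums over $I$. On the half catenoid of waist radius one,
$$
\int\mathcal R=\int_1^\infty\Big(\frac r{\sqrt{r^2-1}}-1-\frac1{2r^2}\Big)2\pi r\,dr=\pi(c_0+1).
$$
By Fatou's lemma,
$\int_U\mathcal R_\pm-|\S^2\setminus U|\ge\pi c_0\sum\lambda_i^2-o(T^2)-O(s^2)$.
Also $\delta^{5/2}=o(\tau^2)$ by Lemma \ref{lemdelta}. Lemma \ref{lemsplit} now gives
\begin{equation}\label{eqlower}
\W-8\pi\ge2\pi\F+\sum_\pm\Big(Q_\pm+\frac12\int|Y_\pm-\nabla\psi_\pm|^2\Big)-o(T^2+\tau^2),
\end{equation}
where $\F$ is formed with the radii $\lambda_i$, $i\in I$, and $n-|I|$ zero radii.

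Compare this with Lemma \ref{lemupper}, using \eqref{eqF}. By \eqref{eqT} we have
$\xi_i\le\ell$, and $|y_i-y_j|\le2$. We obtain
$$
\ell\sum_{i=1}^n(\xi_i-1)^2\le C+(C+\log\ell)\sum_{i=1}^n\xi_i^2 .
$$
Hence $\xi_i\to1$ for all $i=1,\dots,n$. In particular $|I|=m=n$, and there are no
discs $D_j'$. The same comparison then shows
$\limsup\sum_{i\ne j}\xi_i\xi_j\log\frac1{|y_i-y_j|}\le\E_n$. So $p_i=\lim y_i$
defines a Fekete configuration, and \eqref{eqlower} yields the inequality $\ge$ in
\eqref{eqexpansion}. This proves \eqref{eqexpansion}, (1) and (2).

It also shows that the sum over $\pm$ in \eqref{eqlower} is $o(\tau^2)$. So
$\phi_\pm$ is a linear function up to $o(\tau)$ in $W^{2,2}$. Furthermore
$\psi_\pm/\tau\to\sum(\log|y-p_i|-c_0)$ in $W^{1,1}$. From \eqref{eqgrad} and
\eqref{eqmean} we get vectors $a=a_k$ with $|a|\le C\ve$ and
\begin{equation}\label{eqprofile}
u_\pm=\ve+\lan a,y\ran+\tau\,\Gamma_p+o(\tau)\quad\mbox{in }W^{1,1}(\S^2).
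\end{equation}

\emph{The multiplier.} By $W^{2,2}$ estimates for the equation $\div Z=-h$, the
functions $u_\pm/\ve$ subconverge locally uniformly away from the $p_i$ to an
affine function of mean one. Fix a bump function $\zeta\ge0$, supported away from
the $p_i$ in the set where this limit is positive. Replace $u_+$ by $u_++c\zeta$.
For $|c|\le C\tau$ the surface stays embedded. As functions of $c$, both $\W$ and
$\sigma$ have bounded first and second derivatives, and $d\sigma/dc$ is bounded
below by a positive constant. Hence for fixed $\eta\in[-1,1]$
$$
\beta_g(\sigma+\eta\tau)-\beta_g(\sigma)\le\Lambda\eta\tau+C\eta^2\tau^2 .
$$
We have $d(\ve\tau)/d\ve=(2+o(1))\tau$. By \eqref{eqexpansion}, the left hand side
is $-\frac{4\sqrt2}3\pi n\,\eta\tau^2+o(\tau^2)$. Letting $k\to\infty$, and then
$\eta\to0$ from both sides, we obtain (4). Equivalently,
\begin{equation}\label{eqb}
b/\tau\to n .
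\end{equation}

\emph{The profile.} For a conformal Killing field $V$ we have $D\W(V)=0$ and
$\div_\Sigma V=\frac23\div V$, and every linear function arises as $\div V$. Since
$b\ne0$ and $\int x\,d\mu=0$, equation \eqref{eqweak} gives
\begin{equation}\label{eqbary}
\int_\Omega x\,dx=0 .
\end{equation}
(For this use of the two barycenters see \cite{Sei97}.) Thus
$\int(u_++u_-)y=O(\ve^2)$, which means that $a=o(\tau)$ in \eqref{eqprofile}. The
graph of the constant $\ve$ is a round sphere. So by \eqref{eqEL} and \eqref{eqb},
away from the $p_i$ the function $u_\pm-\ve$ solves a linear elliptic equation with
smoothly convergent coefficients, whose right hand side is $O(\tau)$ with all
derivatives. Interior estimates give (3).
\end{proof}

\section{Uniqueness and Symmetry}

From now on we choose the neck parameters canonically: $q_i$ is the Euclidean
barycenter of the curve $\gamma_i\subset\{\theta=0\}$, $2\pi\lambda_i$ is its
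Euclidean length, and $y_i=q_i/|q_i|$.

\begin{pro}\label{prounique}
Let $\Sigma_k,\Sigma'_k$ be normalized minimizers with the same ratio
$\sigma_k\to0$, which converge as in Theorem \ref{main} with the same
nondegenerate configuration $p$. If
\begin{equation}\label{eqgauge}
\Big|\sum_iy_i\times y_i'\Big|\le o(1)\sum_i|y_i'-y_i|,
\end{equation}
then $\Sigma_k=\Sigma_k'$ for large $k$.
\end{pro}

\begin{proof}
Assume that $\Sigma\neq\Sigma'$ along a subsequence. Primes refer to $\Sigma'$. For
$a\in\R^3$ and $l(y)=\lan a,y\ran$ we shall use the conformal Killing field
$$
X_a=\lan a,x\ran x-\tfrac12(1+|x|^2)a=l\sinh t\;\partial_t-\cosh t\;\nabla l .
$$
If $|a|=1$, then $X_a(a)=0$ and $DX_a(a)=\mathrm{id}$.

\emph{Step 1: Matching the necks.} The flow $B_s$ of $X_{y_i'}$ moves $q_i'$ along
its ray. The surfaces $(B_s\Sigma'-B_sq_i')/\tau$ converge, smoothly also in $s$, to
the catenoid dilated by $e^s$. So there are $s_i\to0$ such that the quotient
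$\lambda_i/|q_i|$ is the same for $B_{s_i}\Sigma'$ and for $\Sigma$. The center of the
$i$-th neck of $B_{s_i}\Sigma'$ has direction $y_i'+O(\tau|s_i|)$. We move it to $y_i$
by the shortest rotation $R_i$, whose rotation vector is
$$
y_i'\times y_i+o(|y_i'-y_i|)+O(\tau|s_i|).
$$
Finally we choose $d_i\to0$ such that, with $S_i=e^{d_i}R_iB_{s_i}$, the surfaces
$S_i\Sigma'$ and $\Sigma$ have the same parameters $q_i$ and $\lambda_i$. Note that
$S_i$ is also obtained by applying first $R_i$, then the flow of $X_{R_iy_i'}$, and
then the dilation.

Fix a small $r>0$ such that the balls $B_{4r}(p_i)$ are disjoint. For
$x_k\in\Sigma\cap B_{4r}(p_i)$, the surfaces $\Sigma$ and $S_i\Sigma'$ have the same
oriented limit at the scale $\rho(x_k)$; in case (P) this follows from Lemma
\ref{lemtilt}. In cases (S) and (P) exactly one sheet of $S_i\Sigma'$ has its normal
close to $\nu(x_k)$. Hence near $p_i$ the surface $S_i\Sigma'$ is parametrized by
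$x+\varphi_i(x)\nu(x)$, $x\in\Sigma\cap B_{4r}(p_i)$, where
$\rho^{j-1}|\nabla^j\varphi_i|\to0$ uniformly for each $j\ge0$. Put
\begin{equation*}
\begin{split}
N={}&|b'-b|+\sum_\pm\ \sup_{\S^2\setminus\bigcup B_r(p_i)}|u'_\pm-u_\pm|\\
&+\sum_i\Big(\tau|y_i'-y_i|+\ve|s_i|+|d_i|+\sup_{\Sigma\cap B_{3r}(p_i)}\rho^{-1/2}|\varphi_i|\Big).
\end{split}
\end{equation*}
Then $N>0$. We will reach a contradiction by showing that each term is $o(N)$. We
may assume
$$
N^{-1}\big(b'-b,\ \tau(y_i'-y_i),\ \ve s_i,\ d_i\big)\to(\dot b,\dot p_i,\dot s_i,\dot d_i).
$$

\emph{Step 2: The limit on the spheres.} Under the flow of $X_a$, both graph
functions change with velocity $l\sinh u+\cosh u\,\lan\nabla l,\nabla u\ran$. Apply the
three factors of $S_i$ in turn, using Theorem \ref{main}(3) and $\tau=o(\ve)$. On the
sheet $\pm$ we find, locally uniformly in $B_{4r}(p_i)\setminus\{p_i\}$,
\begin{equation}\label{eqtransfer}
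(1+o(1))\frac{\varphi_i}N=\frac{u_\pm'-u_\pm}N
-\big\lan(\dot p_i\times p_i)\times y,\nabla\Gamma_p\big\ran
+\dot s_i\lan y,p_i\ran\pm\dot d_i+o(1).
\end{equation}
In particular $(u'_\pm-u_\pm)/N$ is locally bounded away from the $p_i$. Subtracting
the equations \eqref{eqEL}, we see that it subconverges locally smoothly to a
function $w_\pm$ with
$$
\P w_\pm+\dot b=0\quad\mbox{on }\S^2\setminus\{p_1,\dots,p_n\},\qquad\P=\Delta(\Delta+2).
$$
Let $\dot\Gamma$ be the derivative of $\Gamma_p$ with respect to $p$ in the direction
$\dot p$. Since $(\dot p_i\times p_i)\times p_i=-\dot p_i$, the difference
$\lan(\dot p_i\times p_i)\times y,\nabla\Gamma_p\ran-\dot\Gamma$ is smooth near $p_i$. So
\eqref{eqtransfer} gives
\begin{equation}\label{eqsing}
w_\pm-\dot\Gamma=\mbox{(smooth function)}+O(|y-p_i|^{1/2})\quad\mbox{near }p_i .
\end{equation}

\emph{Step 3: The constraints.} We claim that for $F$ smooth near $\S^2$
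\begin{equation}\label{eqint}
\begin{split}
\frac1N\Big(\int_{\Omega'}F-\int_\Omega F\Big)&\to\int_{\S^2}F\,(w_++w_-),\\
\frac1N\Big(\int_{\Sigma'}F\,d\mu'-\int_\Sigma F\,d\mu\Big)&\to\int_{\S^2}(2F+\partial_tF)(w_+-w_-).
\end{split}
\end{equation}
This is clear if $F$ vanishes near the $p_i$. Let $\zeta_\varrho(y)$ be a cutoff at
distance $\varrho$ from $p_i$. As $w_\pm\in L^1$, it suffices to bound the left hand
sides for $\zeta_\varrho F$ by $C\varrho+o(1)$.

Deform $\Sigma$ to $S_i\Sigma'$ through the graphs of $c\varphi_i$, $0\le c\le1$, and
deform $\Sigma'$ to $S_i\Sigma'$ by the three flows, each run in unit time. Throughout,
$\partial_\nu\zeta_\varrho\to0$. So we need to bound $\int(1+|H|)|v|$ over
$\{|y-p_i|\le\varrho\}$, where $v$ is the normal velocity. For the graphs the
integrand is at most $CN\rho^{-1/2}$, which suffices. For the flows we pull back to
$\Sigma'$, where the integrand is at most
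$$
CN(1+|h|)\Big(\frac{\sqrt{1-\theta^2}}\tau+\frac{|t|}\ve+1\Big).
$$
By Section \ref{secasy}, the functions $h$, $t$ and $\sqrt{1-\theta^2}$ are $O(\ve)$ in
$L^2(\Sigma')$. By the Cauchy--Schwarz inequality and $\ve^2=o(\tau)$, this handles all
terms but one. The remaining one is
$$
\frac1\tau\int_{\{|y-p_i|\le\varrho\}}\sqrt{1-\theta^2}\,d\hat\mu
\le\sum_\pm\frac1\tau\int_{\{|y-p_i|\le\varrho\}}|\nabla u'_\pm|\le C\varrho+o(1),
$$
by \eqref{eqprofile} with $a=o(\tau)$. This proves \eqref{eqint}.

The two surfaces have the same area and volume, and all four barycenters vanish by
normalization and \eqref{eqbary}. Therefore $w_+$ and $w_-$ are orthogonal to the
affine functions.

\emph{Step 4: We have $\dot b=0$ and $w_\pm=\dot\Gamma$.} Fix $i$ and a cutoff
$\zeta(y)$, supported in $B_r(p_i)$ and equal to $1$ near $p_i$. Let
$\mathcal A\subset\S^2$ be a round annulus about $p_i$ containing the support of
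$\nabla\zeta$ in its interior. We use \eqref{eqweak} with $V=\zeta X$, where $X$ is the
constant field $a$ or the field $X_a$.

Up to a constant, $\W=\frac12\int|A^\circ|^2d\mu$, and this density is conformally
invariant. Hence $D\W(V)$ is a sum of two integrals over $\mathcal A$, of smooth
functions of $(y,u_\pm,\nabla u_\pm,\nabla^2u_\pm)$. Write $\nabla^2_\circ$ for the
trace-free Hessian. Taylor expansion at the totally geodesic slices
$t=\mathrm{const}$ shows that the integrands are
$$
f_\pm(u_\pm)\,\lan\nabla_\circ^2u_\pm,\nabla_\circ^2(\zeta l)\ran
+O(|\nabla u_\pm|^2+|\nabla^2u_\pm|^2).
$$
Here $f_\pm(u)=\pm e^{\mp u}$ for $X=a$, and $f_\pm(u)=\sinh u$ for $X=X_a$. The
remainder is smooth, so its values for $\Sigma$ and $\Sigma'$ differ by
$O(\tau N)=o(\ve N)$.

Near $p_i$ we have $\div_\Sigma V=\frac23\div V$, a function of position only. So
\eqref{eqint} gives $\B'(V)-\B(V)=O(N)$, and by \eqref{eqb}
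$$
b'\B'(V)-b\B(V)=(b'-b)\B(V)+O(\tau N).
$$
For $X=a$ we have $\B(V)\to0$. For $X=X_a$ the field $V$ is tangent to $\S^2$, with
$\div V=\div_{\S^2}V+\zeta l$ there, so that $\B(V)=2\ve\int\zeta l+o(\ve)$.

Now subtract the identities \eqref{eqweak} for the two surfaces, and divide by $N$ and
by $\ve N$ respectively. Since $2\div\div\nabla^2_\circ=\P$, the limits are
$$
\int(w_+-w_-)\P(\zeta l)=0,\qquad
\frac12\int(w_++w_-)\P(\zeta l)+\dot b\int\zeta l=0 .
$$
As $\P\Gamma_p=2\pi(\Delta+2)\sum\delta_{p_j}-n$, we also have
$\int\dot\Gamma\,\P(\zeta l)=0$. Thus the distribution
$\P(w_\pm-\dot\Gamma)+\dot b$, which is supported at the $p_j$, annihilates $\zeta l$ for
every linear $l$. By \eqref{eqsing} and a cutoff argument, it annihilates all test
functions which vanish together with their gradients at the $p_j$. Linear functions
realize every $1$-jet at $p_i$, and $i$ was arbitrary. So the distribution is zero.
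Testing with $1$ gives $\dot b=0$. Then $w_\pm-\dot\Gamma$ is affine, and it vanishes by
Step 3.

\emph{Step 5: We have $\dot p=0$.} Now take $V=\zeta K$ with $K=\omega\times x$, and use
the form \eqref{eqcyl} of $\W$. The densities of $\W$, area and volume are rotation
invariant. So \eqref{eqweak} says that the variation under the flow $\Phi_c$ of
$\zeta K$ of
$$
\sum_\pm\int_{\mathcal A}\Big(\frac14h_\pm^2J_\pm+\frac1{J_\pm}
\pm\frac b6e^{\pm3u_\pm}-\frac34\ve b\,e^{\pm2u_\pm}J_\pm\Big)
$$
vanishes, where the domain moves with the flow. Constants do not contribute, since
$|\Phi_c(\mathcal A)|=|\mathcal A|$. Substitute $u=\ve+\tau v$, subtract the value at
$v=0$, and divide by $\tau^2$. As a function of $b/\tau$ and of the $2$-jet of $v$, the
integrand then converges smoothly. At $b/\tau=n$ the limit is
$$
F(v)=\frac14(\Delta v)^2-\frac12|\nabla v|^2+\frac n2v .
$$
Put $\mathcal I(v)=\frac d{dc}\big|_{c=0}\int_{\Phi_c(\mathcal A)}F(v\circ\Phi_c^{-1})$. Subtract
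the identities for $\Sigma$ and $\Sigma'$, and divide by $N/\tau$. By Step 4 we obtain
\begin{equation}\label{eqDI}
D\mathcal I(\Gamma_p)\,\dot\Gamma=0 .
\end{equation}

We compute $\mathcal I(v)$ for $v=\Gamma_{\tilde p}$, with $\tilde p$ any configuration
near $p$. Away from the $\tilde p_j$, the function $v$ solves the Euler--Lagrange
equation $\P v+n=0$ of $F$. Put $f=\Delta v$ and $\psi=-Kv$. Integration by parts gives,
for any small circle about $\tilde p_i$,
$$
\mathcal I(v)=-\oint\Big(\frac12f\,\partial_r\psi-\frac12\psi\,\partial_rf
-\psi\,\partial_rv+F(v)\lan K,\partial_r\ran\Big).
$$
Write $v=G+G_1+l_1+\mathrm{const}$, with $G=\log|y-\tilde p_i|$,
$G_1=\sum_{j\ne i}\log|y-\tilde p_j|$ and $l_1$ linear. Then $f=-\frac n2-2l_1$. The terms
quadratic in $G$ integrate to zero by symmetry, and so does $\partial_r(KG)$. As the
circle shrinks, the first two terms of the integral tend to $\pi Kf=-2\pi Kl_1$, and
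the last two tend to $2\pi K(G_1+l_1)$, all evaluated at $\tilde p_i$. Hence
$$
\mathcal I(\Gamma_{\tilde p})=-2\pi KG_1(\tilde p_i)
=\pi\lan\nabla_i\E(\tilde p),\omega\times\tilde p_i\ran .
$$
So \eqref{eqDI}, for all $i$ and $\omega$, says that $\dot p$ is in the kernel of the
Hessian of $\E$. By nondegeneracy $\dot p_i=\omega_0\times p_i$ for some $\omega_0$. By
\eqref{eqgauge} we have $\sum p_i\times\dot p_i=0$, and the scalar product with $\omega_0$
gives $\dot p=0$.

Thus $w_\pm=0$. By \eqref{eqtransfer}, $\varphi_i/N$ tends to
$\dot s_i\lan y,p_i\ran\pm\dot d_i$ on the two sheets. Both limits must vanish at $p_i$, so
$\dot s_i=\dot d_i=0$.

\emph{Step 6: The necks.} It follows that for some $i$ there are points $x_k$ with
$\rho(x_k)\to0$ and $|\varphi_i(x_k)|\ge cN\rho(x_k)^{1/2}$. Under a M\"obius map, the left
hand side of \eqref{eqEL} is divided by the cube of the conformal factor. For $S_i$
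this factor is $1+O(|s_i|+|d_i|)$ in $C^1$. Subtracting the equations for $S_i\Sigma'$
and $\Sigma$, we get a linear fourth order equation for $\varphi_i$, whose right hand side
is bounded by
$$
C\big(|b'-b|+\tau|s_i|+\tau|d_i|\big)(1+\ve/\rho)\le CN/\rho .
$$
After rescaling by $\rho(x_k)$, its coefficients converge smoothly to those of $-L^2$,
where $L=\Delta+|A|^2$ is the Jacobi operator of the limiting plane or catenoid. By
$W^{4,q}$ estimates, $\varphi_i/(N\rho(x_k)^{1/2})$ subconverges in $C^3_{loc}$ to a function
$\varphi\ne0$ with $L^2\varphi=0$.

In case (P), $\varphi$ is biharmonic on $\C\setminus\{0\}$ and $|\varphi|\le|z|^{1/2}$. Its
Fourier coefficients are combinations of integer powers of $|z|$, possibly multiplied by
$\log|z|$. So they all vanish, a contradiction.

In case (C) use the standard conformal coordinates $(z,\vartheta)\in\R\times\S^1$ on the
catenoid. We have $\varphi=O(e^{|z|/2})$, and $L\varphi=O(e^{-3|z|/2})$ by interior
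estimates. The Jacobi fields of angular frequency $j$ are spanned by
\begin{gather*}
\tanh z,\ \ 1-z\tanh z\quad(j=0),\qquad
\frac1{\cosh z},\ \ \sinh z+\frac z{\cosh z}\quad(j=1),\\
(j\mp\tanh z)e^{\pm jz}\quad(j\ge2).
\end{gather*}
Hence $L\varphi=0$, and then $\varphi=\lan a+cx,\nu\ran$ comes from a translation and a
dilation. By transversality, the barycenter and length of the curve $\{\theta=0\}$ are
$C^1$ functions of the graph function in $C^3$, uniformly in $k$ after rescaling. They
agree for $\Sigma$ and $S_i\Sigma'$. So their derivative at the catenoid in the direction
$\varphi$ vanishes. This derivative is $(a,2\pi c)$. Thus $\varphi=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
The listed values of $g$ are treated in the Appendix. It suffices to prove each
assertion along a subsequence of any sequence with $\sigma_k\to0$.

Let $\Sigma_k,\Sigma_k'$ be normalized minimizers. After an orthogonal map and relabeling,
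they have the same limit configuration. Rotate $\Sigma_k'$ so as to minimize
$\sum|y_i'-y_i|^2$. Then $\sum y_i\times y_i'=0$, and Proposition \ref{prounique} gives (1).

For (2), let $\Sigma_k'=R_k\Sigma_k$, where $R_k$ are arbitrary rotations about the axis
$\R y_1$ if $g=0$, and about $\R(y_1-y_2)$ if $g=1$. In the first case \eqref{eqgauge} is
trivial. In the second case $z=\frac12(y_1+y_2)\to0$, and we have $y_i'-y_i=R_kz-z$ and
$\sum y_i\times y_i'=2z\times(R_kz-z)$. So \eqref{eqgauge} holds again. Hence
$R_k\Sigma_k=\Sigma_k$ for large $k$, whatever the choice of the $R_k$.

For (3), let $G\subset O(3)$ be the finite symmetry group of the configuration. A symmetry
of $\Sigma_k$ fixes the origin and permutes the $y_i$. So it is close to an element of $G$,
and if it is close to the identity, then it is the identity. The proof of (1), applied
to $Q\Sigma_k$, shows that each $Q\in G$ is a limit of symmetries $Q_k$ of $\Sigma_k$. Thus
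$Q\mapsto Q_k$ is an isomorphism onto the symmetry group of $\Sigma_k$. The invertible
matrix $\sum_{Q\in G}Q_kQ^{-1}$ intertwines the two orthogonal representations of $G$, so
they are conjugate in $O(3)$.
\end{proof}

\section{Appendix}

The Fekete configurations named in the introduction are known to be the only ones. This
is elementary for $n\le4$, and it is proved in \cite{DLT02}, \cite{KY97} and \cite{And96}
for $n=5$, $6$ and $12$; see also \cite{CK07}. We check nondegeneracy, using the
interpolation method of \cite{CK07} when $n\neq5$.

\begin{lem}
The Fekete configurations with $n=1,2,3,4,5,6,12$ are nondegenerate.
\end{lem}

\begin{proof}
The case $n=1$ is trivial. We have $\E=\sum_{i\ne j}f(s_{ij})$, where
$s_{ij}=\lan p_i,p_j\ran$ and $f(s)=-\frac12\log(2-2s)$. All derivatives of $f$ are positive.

For $n=2,3,4$, Taylor expansion of $f$ at $s_0=-1/(n-1)$ gives
$$
\E-\E_n\ge c\,\Big|\sum p_i\Big|^2+c\sum_{i\ne j}(s_{ij}-s_0)^2 .
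$$
So a null vector of the Hessian preserves the centroid and all edge lengths of the simplex
to first order. It is an infinitesimal rotation.

For $n=6$ and $n=12$, let $f_0$ be the Hermite interpolant of $f$ with double nodes $s_a$ at
$-1,0$ and at $-1,-1/\sqrt5,1/\sqrt5$ respectively. Then $f-f_0\ge c\prod(s-s_a)^2$. By
Newton's formula, $f_0$ is a constant plus a positive combination of products of $s+1$, $s$,
$s+1/\sqrt5$ and $s^2-1/5$. These factors, and hence their products, have nonnegative
Legendre coefficients. The octahedron is a spherical $3$-design and the icosahedron is a
$5$-design, so they minimize $\sum_{i\ne j}f_0(s_{ij})$. Therefore
$\E-\E_n\ge c\sum_{i\ne j}\prod_a(s_{ij}-s_a)^2$, and a null vector preserves all edge lengths
to first order. On each triangular face it is then an infinitesimal rotation, and the
rotations of adjacent faces agree.

For $n=5$ use stereographic coordinates, in which
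$$
\E=4\sum_i\log(1+|z_i|^2)-2\sum_{i<j}\log|z_i-z_j|+\mathrm{const}.
$$
With $\eta=e^{2\pi i/3}$, parametrize the points as $\alpha$, $1/\beta$ and
$\eta^j\exp(a_0+a_1\eta^j+a_2\eta^{-j})$, $j=0,1,2$. The quadratic part of $\E$ in
$(\alpha,\beta,a_0,a_1,a_2)\in\C^5$ is
$$
6(\operatorname{Re}a_0)^2+3|a_1-\bar\alpha|^2+3|a_2+\bar\beta|^2+|\alpha+\bar\beta|^2 .
$$
Its kernel has real dimension three.
\end{proof}

\end{document}
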